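\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[hmargin=2.8cm,vmargin=3.4cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\fc}{\colon}
\newcommand{\ol}{\overline}
\newcommand{\tb}{\textbf}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Crit}{Crit}
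\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\std}{std}

\begin{document}

\title{Symplectic quasi-states are Hamiltonian invariant up to a measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{2}
\renewcommand{\labelenumi}{(\roman{enumi})}
\maketitle

\begin{abstract}
We prove that on a closed connected symplectic manifold of dimension at least four, every symplectic quasi-state is a convex combination of a measure and a symplectic quasi-state which is invariant under all Hamiltonian diffeomorphisms. In particular, a simple symplectic quasi-state is either a delta-measure, or is invariant and vanishes on displaceable sets. We also obtain a linearity criterion which extends the theorem of Dickstein--Zapolsky on Aarnes quasi-states to those built from q-functions. Finally, we settle their conjecture on the Wasserstein distance between Aarnes quasi-states and symplectic ones: it holds, even globally, for all doubling metrics, including the Riemannian ones, and fails for some other metrics.
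\end{abstract}

\tableofcontents

\section{Introduction and results}\label{s:intro}

\subsection{Quasi-states and the main result}\label{ss:main}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$. Following Aarnes \cite{Aarnes_QS}, we call $\zeta\fc C(M)\to\R$ a \tb{quasi-state} if it has the following properties:
\begin{itemize}
  \item \tb{(normalization):} $\zeta(1)=1$;
  \item \tb{(monotonicity):} $f\leq g$ implies $\zeta(f)\leq\zeta(g)$;
  \item \tb{(quasi-linearity):} $\zeta$ is linear on $\{h\circ f\,|\,h\in C(\R)\}$ for every $f\in C(M)$.
\end{itemize}
We identify linear quasi-states with Borel probability measures. A quasi-state is \tb{simple} if $\zeta(f^2)=\zeta(f)^2$ for all $f$. It is \tb{symplectic} if it is linear on the span of any two Poisson commuting smooth functions; this notion goes back to Entov--Polterovich \cite{EP}. We call $\zeta$ \tb{invariant} if $\zeta(f\circ\phi)=\zeta(f)$ for all $f\in C(M)$ and all $\phi$ in the group $\Ham(M)$ of Hamiltonian diffeomorphisms. Each quasi-state is represented by a \tb{topological measure} $\tau$, a set function defined on open and on closed sets, see Section \ref{ss:TM}. A closed set $K$ with $\tau(K)=1$ is \tb{superheavy}.

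On a surface all quasi-states are symplectic \cite[Theorem 8.1]{EP}. In higher dimensions two sources of symplectic quasi-states are known: measures, and Floer theory, which produces invariant ones. Dickstein--Zapolsky \cite{DZ} asked whether topological constructions can produce further examples. The basic such construction is due to Aarnes \cite{Aarnes_Constr}. Call a set \tb{solid} if both it and its complement are connected. Suppose that $H^1(M;\Z)=0$, and that $\mu$ is a Borel probability measure for which no two disjoint closed solid sets both have measure $\frac12$. The \tb{Aarnes quasi-state} of $\mu$ is the simple quasi-state for which a closed solid set $K$ is superheavy exactly when $\mu(K)\geq\frac12$; see \cite[Sections 1.1 and 2.3]{DZ}.

\begin{thm}[Dickstein--Zapolsky \cite{DZ}]\label{thm:DZ}
  If $\dim M\geq4$ and $H^1(M;\Z)=0$, then every symplectic Aarnes quasi-state on $M$ is a delta-measure.
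\end{thm}

Our main result constrains \emph{all} symplectic quasi-states, with no assumption on their origin or on the topology of $M$. A quasi-state is \tb{proper} if for each $\epsilon>0$ there is a finite open cover $(U_i)$ of $M$ with $\sum_i\tau(U_i)<\epsilon$. By a theorem of Svistula \cite{Svistula}, see also Butler \cite[Section 4]{Butler_Decomp}, every quasi-state can be written as
\begin{equation}\label{eqn:decomp}
  \zeta=(1-a)\nu+a\zeta_0\,,
\end{equation}
where $a\in[0,1]$, $\nu$ is a Borel probability measure, and $\zeta_0$ is a proper quasi-state. Here and below a term with coefficient zero is to be omitted.

\begin{thm}[\tb{Main result}]\label{thm:main}
  Let $\dim M\geq 4$. Then every proper symplectic quasi-state on $M$ is invariant. Consequently:
  \begin{enumerate}
    \item every symplectic quasi-state on $M$ is a convex combination of a Borel probability measure and an invariant symplectic quasi-state;
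    \item every simple symplectic quasi-state on $M$ is either a delta-measure or invariant.
  \end{enumerate}
\end{thm}

Recall that a compact set $K$ is \tb{displaceable} if $\phi(K)\cap K=\varnothing$ for some $\phi\in\Ham(M)$. The \tb{median quasi-state} is the Aarnes quasi-state of the normalized area on $S^2$. The \tb{pushforward} of $\zeta$ by a continuous map $\pi$ is given by $\pi_*\zeta(f)=\zeta(f\circ\pi)$.

\begin{coroll}\label{cor:main}
  Let $\dim M\geq4$ and let $\zeta$ be a symplectic quasi-state on $M$.
  \begin{enumerate}
    \item If $\zeta$ has a displaceable superheavy set, then it is linear.
    \item If $\zeta$ is simple and nonlinear, then it vanishes on all functions with displaceable support.
    \item If $M=S^2\times M'$ with a product form, $\pi\fc M\to S^2$ is the projection, and $\pi_*\zeta$ is simple, then $\pi_*\zeta$ is a delta-measure or the median quasi-state.
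  \end{enumerate}
\end{coroll}

\begin{rem}
  The assumption on the dimension is necessary. The Aarnes quasi-state of the uniform measure on three points of $S^2$ is simple, symplectic, and nonlinear. A smooth arc through the three points is superheavy and displaceable, so this quasi-state is not invariant.
\end{rem}

A quasi-state built from the symplectic volume alone is automatically invariant, so Theorem \ref{thm:main} says nothing against it. The same method, however, gives a second constraint, which does not refer to $\omega$ at all. Fix a connected finite graph $\Gamma$ smoothly embedded in $M$, and let $\cD$ be the collection of compact domains in $M$ isotopic to a smooth regular neighborhood of $\Gamma$. If $\Gamma$ is a point, $\cD$ consists of the smoothly embedded closed balls.

\begin{thm}\label{thm:linearity}
  Let $\dim M\geq4$. A symplectic quasi-state on $M$, represented by $\tau$, is linear if and only if there is a Borel probability measure $\mu$ such that $\tau(D_k)\to1$ for every sequence $D_k\in\cD$ with $\mu(D_k)\to1$.
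\end{thm}

Balls are solid, so this contains Theorem \ref{thm:DZ}. It also applies to the quasi-states obtained from a measure $\mu$ and a q-function $q$ \cite{Aarnes_Rustad,Butler_q}, because for those $\tau(K)=q(\mu(K))$ on closed solid sets, and $q(t)\to1$ as $t\to1$. Thus none of them is both symplectic and nonlinear. For this construction, this answers a question raised in \cite[Section 1.3]{DZ}.

\subsection{The conjecture of Dickstein and Zapolsky}\label{ss:conj}

Let $d$ be a metric inducing the topology of $M$. The \tb{Wasserstein distance} between quasi-states, introduced in \cite{DZ_Approx}, is
$$W_1(\zeta,\eta)=\sup\{\zeta(f)-\eta(f)\,|\,f\text{ is $1$-Lipschitz with respect to }d\}\,.$$
Let $\Delta\subset\cP\subset\cS$ be the sets of delta-measures, of Borel probability measures, and of symplectic quasi-states on $M$. In the setting of Theorem \ref{thm:DZ}, it is conjectured in \cite[Section 1.3]{DZ} that for every such $d$ there is $c>0$ with $W_1(\zeta,\cS)\geq c\,W_1(\zeta,\Delta)$ for all Aarnes quasi-states $\zeta$ in some neighborhood of $\Delta$.

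Recall that $d$ is \tb{doubling} if every ball can be covered by a uniformly bounded number of balls of half the radius. Riemannian metrics on $M$ are doubling.

\begin{thm}\label{thm:conj}
  Let $\dim M\geq4$.
  \begin{enumerate}
    \item For every metric $d$ inducing the topology of $M$ there are $c,r>0$ such that
    $$W_1(\zeta,\cS)\geq c\,W_1(\zeta,\cP)$$
    for all simple quasi-states $\zeta$ with $W_1(\zeta,\Delta)<r$, and, if $H^1(M;\Z)=0$, for all Aarnes quasi-states $\zeta$.
    \item If $d$ is doubling, item (i) holds with $\Delta$ in place of $\cP$. In particular the conjecture holds for $d$, with no restriction to a neighborhood of $\Delta$.
    \item If $H^1(M;\Z)=0$, there is a metric inducing the topology of $M$ for which the conjecture fails.
  \end{enumerate}
\end{thm}

\subsection{Cutting thin tubes and an overview of the proof}\label{ss:overview}

Topological measures need not be subadditive: joining sets of measure zero by thin tubes may produce a set of measure one. Our starting point is that for symplectic quasi-states in dimension at least four, a thin tube can be cut. The reason is that there is a proper map $\R^{2n}\to\R^2$ with Poisson commuting components which is injective on a straight line. This gives a form of subadditivity, Lemma \ref{lem:cut}, whose price is that the two pieces are enlarged by a box comparable to the width of the tube. Theorem \ref{thm:linearity} follows quickly from this lemma.

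For the main result we exploit the fact that the box may be stretched by any conformally symplectic map. Let $\zeta$ be proper and symplectic, and perturb a function $G$ within tubes of width $\delta$ which follow its Hamiltonian flow for time $T$. Cutting off the perturbation shows that $\zeta(G)$ changes by $O(\delta^2/T)$, up to an error which properness makes negligible. On the other hand, the time-$t$ map of a Hamiltonian supported in a flow box of length $T$ is a product of a bounded number of maps, each supported in such tubes with $\delta^2\sim |t|$. Hence the rate of change of $\zeta(G)$ under this flow is $O(1/T)$. A covering argument extends the estimate to the complement of the short periodic orbits of $G$. After a small change of $G$, the nonconstant short orbits lie on symplectic surfaces, which can locally be pushed off themselves by arbitrarily small Hamiltonian diffeomorphisms. This gives the estimate everywhere, and we let $T\to\infty$.

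\subsection{Discussion}\label{ss:discussion}

The first constraint of this kind is an unpublished theorem of Polterovich, recorded in \cite[Section 1.3]{DZ} together with a quantitative version due to Dickstein. It says that the two projections of a symplectic quasi-state on $S^2\times S^2$ cannot both be Aarnes quasi-states of uniform three-point measures. Corollary \ref{cor:main} (iii) shows that not even one of them can. In \cite{DZ_Approx} the Entov--Polterovich quasi-states on $\C P^n$ and $S^2\times S^2$ were shown to lie at a positive distance from the Aarnes quasi-states in dimension at least four. The proof of Theorem \ref{thm:DZ} in \cite{DZ} rests on symplectic folding and on perturbing a superheavy Lagrangian torus. We use neither, but we follow these authors in testing $\zeta$ against many explicit commuting families of functions.

Several familiar ideas enter our argument. The passage from commuting functions to subadditivity is as in \cite{EP}, and the factorization in Section \ref{ss:one_box} is a quantitative form of Banyaga's fragmentation \cite{Banyaga}. Section \ref{ss:long} uses a Vitali-type construction of Rokhlin towers. For instantaneous displacement of non-Lagrangian submanifolds see \cite{LS}. The counterexample in Theorem \ref{thm:conj} (iii) comes from concentration of measure on expanders \cite{AM}.

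The original definition in \cite{EP} had two more axioms: vanishing on functions with displaceable support, and invariance under symplectic isotopies. If $\dim M\geq4$ and $H^1(M;\Z)=0$, our results show that both are automatic for nonlinear simple symplectic quasi-states. We do not prove vanishing for proper quasi-states which are not simple, nor do we classify the invariant ones. In particular, we do not answer the question of Entov--Polterovich whether the standard four-torus carries a nonlinear symplectic quasi-state; Theorem \ref{thm:main} reduces it to the invariant case. Dickstein \cite{Dickstein_thick} recently found an obstruction for certain irrational tori, under the additional assumption of a Poisson bracket inequality.

\paragraph*{Organization of the paper.} Section \ref{s:prelims} contains the background. In Section \ref{s:cutting} we prove the cutting lemma and two estimates derived from it. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{s:pf_main}, and Theorems \ref{thm:linearity} and \ref{thm:conj} in Section \ref{s:applications}.

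\section{Preliminaries}\label{s:prelims}

From now on $n\geq2$. We write $\|\cdot\|$ for the uniform norm of a function, and $\ol B_y(r)$ for the closed $\ell^\infty$-ball in a Euclidean space. We fix a Riemannian metric on $M$. Until Section \ref{ss:pf_conj}, distances and diameters in $M$ refer to it, and $\dist(\psi,\id)=\max_x\dist(\psi(x),x)$.

\subsection{Quasi-states and topological measures}\label{ss:TM}

A topological measure is a monotone $[0,1]$-valued function $\tau$ on the sets which are open or closed. It satisfies $\tau(M)=1$, is additive on finite disjoint unions which are again open or closed, and is regular: for closed $K$, $\tau(K)$ is the infimum of $\tau(U)$ over open $U\supset K$. By \cite{Aarnes_QS}, the formulas
\begin{equation}\label{eqn:rep}
  \zeta(f)=\min f+\int_{\min f}^{\max f}\tau(\{f\geq s\})\,ds\,,\qquad \tau(K)=\inf\{\zeta(f)\,|\,f\geq1_K\}
\end{equation}
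define a bijection between quasi-states and topological measures. In particular $\zeta(f)\leq\tau(U)$ if $0\leq f\leq1$ and $f$ is supported in the open set $U$, and $\min_Kf\leq\zeta(f)\leq\max_Kf$ if $K$ is superheavy. Applying \eqref{eqn:rep} to $-f$ and $-g$, we get
\begin{equation}\label{eqn:difference}
  \zeta(f)-\zeta(g)=\int_\R\big(\tau(\{g\leq s\})-\tau(\{f\leq s\})\big)\,ds\,.
\end{equation}
Every quasi-state satisfies $|\zeta(f)-\zeta(g)|\leq\|f-g\|$. The pushforward $\pi_*\zeta$ is represented by $K\mapsto\tau(\pi^{-1}(K))$. A quasi-state is simple if and only if $\tau$ only takes the values $0$ and $1$, and then $\zeta(h\circ f)=h(\zeta(f))$ for all $h\in C(\R)$ \cite{Aarnes_Pure}.

For $r>0$ put
$$m_\zeta(r)=\sup\Big\{\sum_{i=1}^k\tau(K_i)\,\Big|\,k\geq 1,\ K_1,\dots,K_k\text{ pairwise disjoint compact sets of diameter}\leq r\Big\}\,.$$
For any homeomorphism $\psi$ of $M$ we have
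\begin{equation}\label{eqn:modulus}
  m_{\psi_*\zeta}(r)\leq m_\zeta\big(r+2\dist(\psi,\id)\big)\,.
\end{equation}

\begin{lemma}\label{lem:proper}
  \begin{enumerate}
    \item If $\zeta$ is proper, then $m_\zeta(r)\to0$ as $r\to0$.
    \item A simple quasi-state is either a delta-measure or proper.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) Let $(U_j)$ be a finite open cover with $\sum_j\tau(U_j)<\epsilon$, and let $r$ be less than a Lebesgue number of it. Assign each $K_i$ to some $U_j$ containing it. The sets assigned to $U_j$ contribute at most $\tau(U_j)$, so $m_\zeta(r)<\epsilon$.

  (ii) If some point is superheavy, $\zeta$ is the evaluation at that point. Otherwise, by regularity, every point has an open neighborhood $U$ with $\tau(U)=0$, and finitely many of these cover $M$.
\end{proof}

Note that if $\zeta$ is symplectic, then so is $\zeta_0$ in \eqref{eqn:decomp}. Also, pushforwards by symplectomorphisms preserve the class of proper symplectic quasi-states.

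\subsection{Symplectic geometry}\label{ss:sympl}

Our conventions are $\omega(X_f,\cdot)=-df$ and $\{f,g\}=df(X_g)$. The flow of $X_f$ is $\phi_f^t$. On $\C^n$ we use the coordinates $z_j=x_j+iy_j$ and the form $\omega_{\std}=\sum_jdx_j\wedge dy_j$.

\begin{defin}
  Let $G\in C^\infty(M)$. A \tb{flow box} of $G$ of half-length $\ell$ is a symplectic embedding
  $$\iota\fc\big((-\ell,\ell)\times V,\ dp\wedge dq+\omega_{\std}\big)\hookrightarrow M\qquad\text{with}\qquad G\circ\iota=p\,.$$
  Here $q\in(-\ell,\ell)$, and $V\subset\R(p)\times\R^{2n-2}(w)$ is open and bounded, but not necessarily connected.
\end{defin}

In a flow box $X_G=\partial_q$. Finitely many flow boxes of the same half-length with disjoint images can be regarded as a single one, by translating their domains apart in the $w$-direction.

Let $\Crit G$ be the set of critical points of $G$, and for $L>0$ put
$$\Per_L(G)=\{x\in M\,|\,\phi_G^t(x)=x\text{ for some }t\in(0,L]\}\supset\Crit G\,.$$
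Passing to a multiple, we may always take $t\in[L/2,L]$, so this set is closed. If $x\notin\Per_L(G)$ and $2\ell\leq L$, there is a flow box of half-length $\ell$ with $x\in\iota(\{0\}\times V)$. Indeed, near $x$ there are Darboux coordinates $(q,p,w)$ with $p=G$ and $q(x)=0$. Extend the parametrization by the flow of $G$. The extension is a symplectic immersion which is injective on the compact segment through $x$ given by $|q|\leq\ell$, and hence near this segment.

A nonconstant closed orbit of $G$ is \tb{nonresonant} if the linearization of its first return map, within its energy level, has no root of unity as an eigenvalue. We will use the following part of Robinson's Hamiltonian Kupka--Smale theorem.

\begin{thm}[{Robinson \cite{Robinson}; see also \cite[Chapter 8]{Abraham_Marsden}}]\label{thm:Robinson}
  For $G$ in a residual, and hence dense, subset of $C^\infty(M)$, all but countably many nonconstant closed orbits of $G$ are nonresonant.
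\end{thm}

\section{Cutting thin tubes}\label{s:cutting}

In this section $\zeta$ is an arbitrary symplectic quasi-state, represented by $\tau$. We fix the constant $R=80n$.

\subsection{Necks}\label{ss:necks}

Let $Z_\pm\subset[-R,R]^{2n}$ be the half-tubes on which $\pm x_1\geq0$ and all the other coordinates lie in $[-1,1]$.

\begin{defin}
  Let $A,B\subset M$ be compact. A \tb{neck} for $(A,B)$ is a smooth embedding $j\fc[-R,R]^{2n}\hookrightarrow M$ such that $j^*\omega$ is a positive constant multiple of $\omega_{\std}$, and
  $$A\cap\im j\subset j(Z_-)\,,\qquad B\cap\im j\subset j(Z_+)\,.$$
\end{defin}

\begin{lemma}[\tb{Cutting lemma}]\label{lem:cut}
  Let $Q$ be the union of the images of finitely many pairwise disjoint necks for $(A,B)$. If $A\cap B\subset Q$, then
  $$\tau(A\cup B)\leq\tau(A\cup Q)+\tau(B\cup Q)\,.$$
\end{lemma}
\begin{proof}
  Rescale the coordinates so that each neck is parametrized by $[-8,8]^{2n}$. The half-tubes then have radius $\frac1{10n}$. In each neck consider
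  $$\alpha=\operatorname{Re}\big(z_1\ol{(z_2+1)}\big)=x_1+x_1x_2+y_1y_2\,,\qquad \beta=|z_1|^2+|z_2+1|^2+\sum_{i\geq3}|z_i|^2\,.$$
  The flow of $\beta$ multiplies $z_1$ and $z_2+1$ by the same unit complex number, so $\{\alpha,\beta\}=0$. On $Z_-\cup Z_+$ we have $|\alpha-x_1|<1$, and also $\beta<25$ wherever $|x_1|\leq4$. The set $\{\beta\leq36\}$ is contained in $[-7,7]^{2n}$.

  Choose smooth $\chi,\kappa\fc\R\to[0,1]$ such that $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$, $\kappa=1$ on $(-\infty,25]$, and $\kappa=0$ on $[36,\infty)$. Define $f_0,g_0\in C^\infty(M)$ by
  $$f_0=\chi(\alpha)\kappa(\beta)\,,\qquad g_0=\chi(-\alpha)\kappa(\beta)$$
  in each neck, and by zero elsewhere. These functions Poisson commute.

  Let $A',B'$ be the compact sets obtained from $A,B$ by deleting the open cube $(-4,4)^{2n}$ from each neck. Then $f_0=1$ on $A\setminus A'$ and $g_0=1$ on $B\setminus B'$. On $A'\cap Q$ we have $x_1\leq-4$, hence $\alpha<-3$; likewise $\alpha>3$ on $B'\cap Q$. Since $A\cap B\subset Q$, it follows that
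  $$A'\cap B'=A'\cap\supp g_0=B'\cap\supp f_0=\varnothing\,.$$
  Let $U\supset A\cup Q$ and $U'\supset B\cup Q$ be open. Pick smooth nonnegative functions $f_1,g_1$, supported in $U,U'$ and equal to $1$ on $A',B'$ respectively, such that
  $$\supp f_1\cap\supp g_1=\supp f_1\cap\supp g_0=\supp g_1\cap\supp f_0=\varnothing\,.$$
  Then $f_0+f_1$ commutes with $g_0+g_1$. Take a smooth $h\fc\R\to[0,1]$ with $h(0)=0$ and $h=1$ on $[1,\infty)$, and put $f=h\circ(f_0+f_1)$, $g=h\circ(g_0+g_1)$. These functions commute, are supported in $U,U'$, and equal $1$ on $A,B$ respectively. Therefore
  $$\tau(A\cup B)\leq\zeta(f+g)=\zeta(f)+\zeta(g)\leq\tau(U)+\tau(U')\,.$$
  The regularity of $\tau$ finishes the proof.
\end{proof}

\subsection{The total measure of thin tubes}\label{ss:tubes}

For the rest of this section fix $G\in C^\infty(M)$, a flow box $\iota\fc(-\ell,\ell)\times V\hookrightarrow M$ of $G$, a compact set $Y\subset V$, and $T>0$ with $RT<\ell$. We identify the flow box with its image. \emph{The constants $C$, and the meaning of `small $\delta$,' depend on these data only, and not on $\zeta$.}

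\begin{lemma}\label{lem:tubes}
  There is $C$ such that the following holds for small $\delta>0$. If $E_1,\dots,E_k$ are pairwise disjoint compact sets with $E_i\subset[-RT,RT]\times\ol B_{y_i}(\delta)$ for some $y_i\in Y$, then
  $$\sum_i\tau(E_i)\leq C\,m_\zeta(C\delta)\,.$$
\end{lemma}
\begin{proof}
  Each $E_i$ lies in one of the tubes $F_y=[-RT,RT]\times\ol B_y(2\delta)$, where $y$ runs over the points of $\delta\Z^{2n-1}$ within $\ell^\infty$-distance $\delta$ of $Y$. Thus $\sum_i\tau(E_i)\leq\sum_y\tau(F_y)$. Sort the points $y$ into $(5R)^{2n-1}$ classes modulo $5R\delta\Z^{2n-1}$. The tubes of one class are pairwise disjoint, so it suffices to bound $\tau(F)$, where $F$ is their union.

  Let $A$, respectively $B$, be the union of the sets $F\cap\{5R\delta i\leq q\leq5R\delta(i+1)\}$ over even, respectively odd, integers $i$. Consider the cubes of radius $2R\delta$ centered at the points $(5R\delta i,y)$, where $|5R\delta i|\leq RT$ and $y$ is in our class. For small $\delta$ they lie in the flow box. They are pairwise disjoint, each meets only one of the tubes, and their union $Q$ contains $A\cap B$. Each is the image of a neck for $(A,B)$, namely
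  $$(x_1,y_1,z_2,\dots,z_n)\mapsto(5R\delta i,y)+2\delta(\pm x_1,\mp y_1,z_2,\dots,z_n)$$
  for a suitable choice of sign. Both $A\cup Q$ and $B\cup Q$ are finite disjoint unions of compact sets of $\ell^\infty$-diameter at most $9R\delta$. Since $\iota$ is Lipschitz on compact sets, Lemma \ref{lem:cut} gives $\tau(F)\leq2m_\zeta(C\delta)$.
\end{proof}

\subsection{Perturbations supported in thin tubes}\label{ss:columns}

The important feature of the next estimate is that its first term does not depend on the size of the perturbation.

\begin{prop}\label{prop:columns}
  There is $C$ such that the following holds for small $\delta>0$. Let $\Xi\subset\R^{2n-2}$ be a set whose points are at $\ell^\infty$-distance at least $3R\delta$ from each other. Let $u\in C(M)$ satisfy $\|u\|\leq\delta$ and vanish outside
  $$\Big\{(q,p,w)\in[-T,T]\times Y\,\Big|\,w\in\bigcup_{\xi\in\Xi}\ol B_\xi(\delta)\Big\}\,.$$
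  Then
  $$|\zeta(G+u)-\zeta(G)|\leq\frac{3R\delta^2}{T}+C\big(\|u\|+\delta^2\big)\,m_\zeta(C\delta)\,.$$
\end{prop}
\begin{proof}
  Put $\theta=\delta^2/T$ and $v=\|u\|+3R\theta$. For small $\delta$ we have $v\leq2\delta$. For $s\in\R$, let $\Xi_s$ be the finite set of those $\xi\in\Xi$ for which $[s,s+v]\times\ol B_\xi(\delta)$ meets $Y$. For $\xi\in\Xi_s$ put
  $$E_{s,\xi}=[-RT,RT]\times[s,s+v]\times\ol B_\xi(R\delta)\,.$$
  This set is contained in $[-RT,RT]\times\ol B_y(2R\delta)$ for some $y\in Y$, and in particular it lies in the flow box. We claim that
  \begin{equation}\label{eqn:levelwise}
    e(s):=\tau(\{G+u\leq s\})-\tau(\{G\leq s+3R\theta\})\leq\sum_{\xi\in\Xi_s}\tau(E_{s,\xi})\,.
  \end{equation}
  To see this, put $p_0=s+2R\theta$ and
  \begin{align*}
    A&=\{G\leq s\}\cup\bigcup_{\xi\in\Xi_s}[-T,T]\times[s,p_0]\times\ol B_\xi(\delta)\,,\\
    B&=\bigcup_{\xi\in\Xi_s}[-T,T]\times[p_0,s+v]\times\ol B_\xi(\delta)\,.
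  \end{align*}
  At a point where $G+u\leq s<G$ we have $u\neq0$ and $G\leq s+\|u\|$. Hence $\{G+u\leq s\}\subset A\cup B$. For $\xi\in\Xi_s$ define $j_\xi$ on $[-R,R]^{2n}$ by
  $$q=Ty_1\,,\qquad p=p_0+\theta x_1\,,\qquad w=\xi+\delta(z_2,\dots,z_n)\,.$$
  Since $T\theta=\delta^2$, we have $j_\xi^*\omega=\delta^2\omega_{\std}$. The image of $j_\xi$ lies in $E_{s,\xi}\cap\{s+R\theta\leq G\leq s+3R\theta\}$. These images are therefore disjoint from each other and from $\{G\leq s\}$, and each $j_\xi$ is a neck for $(A,B)$. Their union $Q$ contains $A\cap B$, and
  $$A\cup Q\subset\{G\leq s+3R\theta\}\,,\qquad B\cup Q\subset\bigsqcup_{\xi\in\Xi_s}E_{s,\xi}\,.$$
  Thus \eqref{eqn:levelwise} follows from Lemma \ref{lem:cut}.

  For fixed $s$, the sets $E_{s+2kv,\xi}$, where $k\in\Z$ and $\xi\in\Xi_{s+2kv}$, form a finite pairwise disjoint family. By \eqref{eqn:levelwise} and Lemma \ref{lem:tubes}, applied with $2R\delta$ in place of $\delta$, we get $\sum_ke(s+2kv)\leq C\,m_\zeta(C\delta)$. Now \eqref{eqn:difference} yields
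  $$\zeta(G)-3R\theta-\zeta(G+u)=\int_\R e(s)\,ds=\int_0^{2v}\sum_{k\in\Z}e(s+2kv)\,ds\leq2vC\,m_\zeta(C\delta)\,.$$
  After enlarging $C$, this is the required upper bound on $\zeta(G)-\zeta(G+u)$. For the lower bound, apply the same argument to $-G$ and $-u$, using the flow box $(q,p,w)\mapsto\iota(-q,-p,w)$.
\end{proof}

\section{Proof of Main result}\label{s:pf_main}

In Sections \ref{ss:seminorm}--\ref{ss:short} \emph{all quasi-states are proper and symplectic}, and $G\in C^\infty(M)$. The constants $c_1,c_2$ below depend only on $n$.

\subsection{A seminorm measuring non-invariance}\label{ss:seminorm}

For $H\in C^\infty(M)$ define
$$N_{\zeta,G}(H)=\limsup_{t\to0,\ \psi\to\id}\frac{|\zeta(G\circ\phi_H^t\circ\psi)-\zeta(G\circ\psi)|}{|t|}\,,$$
where $\psi$ ranges over $\Ham(M)$, and $\psi\to\id$ means that $\dist(\psi,\id)\to0$.

\begin{lemma}\label{lem:seminorm}
  \begin{enumerate}
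    \item $N_{\zeta,G}$ is a seminorm on $C^\infty(M)$, and $N_{\zeta,G}(H)\leq\|\{G,H\}\|$.
    \item Let $(\phi_s)_{s\in[0,1]}$ be the isotopy generated by a time-dependent Hamiltonian $(H_s)$. If $N_{\eta,G}(H_s)\leq b$ for all $s$ and all $\eta$, then $|\zeta(G\circ\phi_1)-\zeta(G)|\leq b$ for all $\zeta$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) The bound follows from $\|G\circ\phi_H^t-G\|\leq|t|\,\|\{G,H\}\|$, and homogeneity from $\phi^t_{aH}=\phi_H^{at}$. Next, $\|G\circ\phi^t_{H+H'}-G\circ\phi_H^t\circ\phi_{H'}^t\|=O(t^2)$. Putting $\psi'=\phi_{H'}^t\circ\psi$, we obtain
  \begin{multline*}
    |\zeta(G\circ\phi^t_{H+H'}\circ\psi)-\zeta(G\circ\psi)|\\ \leq|\zeta(G\circ\phi_H^t\circ\psi')-\zeta(G\circ\psi')|+|\zeta(G\circ\phi_{H'}^t\circ\psi)-\zeta(G\circ\psi)|+O(t^2)\,.
  \end{multline*}
  Since $\psi'\to\id$, the triangle inequality follows.

  (ii) The function $s\mapsto\zeta(G\circ\phi_s)$ is Lipschitz, and $\|G\circ\phi_{s+t}-G\circ\phi^t_{H_s}\circ\phi_s\|=O(t^2)$. Wherever its derivative exists, it is thus at most $N_{\eta,G}(H_s)$ in absolute value, where $\eta=(\phi_s)_*\zeta$.
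\end{proof}

\subsection{Hamiltonians supported in one flow box}\label{ss:one_box}

\begin{prop}\label{prop:one_box}
  There is $c_1$ with the following property. If $\iota\fc(-\ell,\ell)\times V\hookrightarrow M$ is a flow box of $G$, $RT<\ell$, and $\supp H\subset\iota((-T,T)\times V)$, then $N_{\zeta,G}(H)\leq c_1\|H\|/T$.
\end{prop}
\begin{proof}
  We may assume that $\|H\|=1$. Choose a compact $Y\subset V$ with $\supp H\subset\iota([-T,T]\times Y)$.

  Fix a smooth function $\rho\geq0$ on $\R^{2n-2}$, supported in $\ol B_0(\frac12)$, whose translates by $\frac12\Z^{2n-2}$ sum to $1$. Let $\Xi_1,\dots,\Xi_k$ be the cosets of $3R\Z^{2n-2}$ in $\frac12\Z^{2n-2}$, and let $\chi_i$ be the sum of the translates of $\rho$ by the points of $\Xi_1\cup\dots\cup\Xi_i$. Thus $\chi_0=0$ and $\chi_k=1$. Let $\Lambda>0$ bound the first partial derivatives of all the $\chi_i$. The numbers $k$ and $\Lambda$ depend only on $n$.

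  For small $t\neq0$ put
  $$\delta=\sqrt{4\Lambda|t|}\,,\qquad H_i=\chi_i(w/\delta)H\,,\qquad\phi_i=\phi_{H_i}^t\,,$$
  where $H_i$ is extended by zero to $M$. Then $\phi_0=\id$ and $\phi_k=\phi_H^t$. In what follows, $C$ denotes constants independent of $t$ and $\psi$. The $q$- and $p$-components of $X_{H_i}$ are bounded by $C$, and its $w$-components by $\Lambda/\delta+C$. Hence $\dist(\phi_i,\id)\to0$ as $t\to0$. Moreover, along a trajectory of $H_i$ of duration $|t|$, the coordinate $p$ changes by at most $C|t|$, and each $w$-coordinate by at most $\delta/4+C|t|\leq\delta/2$.

  Put $u_i=G\circ\phi_i\circ\phi_{i-1}^{-1}-G$. Then $\|u_i\|\leq2C|t|\leq\delta$ for small $t$, and $u_i$ vanishes outside $\supp H$. Let $x\in\supp H$ be such that $w(x)$ is at $\ell^\infty$-distance greater than $\delta$ from $\delta\Xi_i$. Along the trajectory of $H_{i-1}$ from $\phi_{i-1}^{-1}(x)$ to $x$ this distance stays greater than $\delta/2$, so $H_i=H_{i-1}$ near that trajectory. Therefore $\phi_i(\phi_{i-1}^{-1}(x))=x$ and $u_i(x)=0$. Thus $u_i$ satisfies the assumptions of Proposition \ref{prop:columns} with $\Xi=\delta\Xi_i$.

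  Given $\psi\in\Ham(M)$, apply that proposition to $\eta_i=(\phi_{i-1}\circ\psi)_*\zeta$:
  $$|\zeta(G\circ\phi_i\circ\psi)-\zeta(G\circ\phi_{i-1}\circ\psi)|=|\eta_i(G+u_i)-\eta_i(G)|\leq\frac{12R\Lambda|t|}{T}+C|t|\,m_{\eta_i}(C\delta)\,.$$
  By \eqref{eqn:modulus} and Lemma \ref{lem:proper}, $m_{\eta_i}(C\delta)\to0$ as $t\to0$ and $\psi\to\id$. Summing over $i$ proves the claim with $c_1=12kR\Lambda$.
\end{proof}

Call a linear functional $\lambda$ on $C^\infty(M)$ \tb{dominated} if $|\lambda(H)|\leq N_{\zeta,G}(H)$ for all $H$. By the Hahn--Banach theorem,
\begin{equation}\label{eqn:HB}
  N_{\zeta,G}(H)=\max\{\lambda(H)\,|\,\lambda\text{ dominated}\}\,.
\end{equation}
Every noncritical point of $G$ lies in the slice $\{q=0\}$ of some flow box. So by Proposition \ref{prop:one_box}, a dominated $\lambda$ is locally bounded in the uniform norm on $M\setminus\Crit G$. It is therefore given there by a signed Radon measure, which we also denote by $\lambda$. In the notation of the proposition, its total variation satisfies
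\begin{equation}\label{eqn:box_measure}
  |\lambda|\big(\iota((-T,T)\times V)\big)\leq c_1/T\,.
\end{equation}

\subsection{Away from short periodic orbits}\label{ss:long}

\begin{prop}\label{prop:long}
  There is $c_2$ such that $|\lambda|(M\setminus\Per_L(G))\leq c_2/L$ for all $\zeta$, $G$, $L$, and all dominated $\lambda$. Consequently, if $\supp H\cap\Per_L(G)=\varnothing$, then
  \begin{equation}\label{eqn:integrated}
    |\zeta(G\circ\phi_H^t)-\zeta(G)|\leq c_2|t|\,\|H\|/L\qquad\text{for all }\zeta\text{ and all }t\in\R\,.
  \end{equation}
\end{prop}
\begin{proof}
  Let $K\subset M\setminus\Per_L(G)$ be compact, and put $\ell=L/8$ and $T=\ell/(2R)$. There are finitely many flow boxes $\iota_i\fc(-4\ell,4\ell)\times V_i\hookrightarrow M$ such that the sets $\iota_i((-\ell,\ell)\times V_i)$ cover $K$. Define Borel sets $Y_i\subset V_i$ inductively by
  $$Y_i=\Big\{y\in V_i\,\Big|\,\iota_i(0,y)\notin\bigcup_{j<i}\iota_j([-2\ell,2\ell]\times Y_j)\Big\}\,.$$
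  In every flow box the flow of $G$ is the translation in $q$. It follows that the sets $\iota_i([-\ell,\ell]\times Y_i)$ are pairwise disjoint, and that the sets $\iota_i((-3\ell,3\ell)\times Y_i)$ cover $K$. Thus $K$ is covered by the sets
  $$K_a=\bigcup_i\iota_i\big((a-T,a+T)\times Y_i\big)\,,\qquad a\in T\Z\,,\ |a|<3\ell\,,$$
  of which there are fewer than $12R$.

  Fix such $a$, and compact sets $Y_i'\subset Y_i$. The compact sets $\iota_i([a-\ell,a+\ell]\times Y_i')$ are pairwise disjoint, being the images of disjoint sets under $\phi_G^a$. They remain disjoint when each $Y_i'$ is replaced by a small open neighborhood. After the shift of $q$ by $a$, we thus obtain a single flow box of half-length $\ell>RT$. By \eqref{eqn:box_measure},
  $$|\lambda|\Big(\bigcup_i\iota_i\big((a-T,a+T)\times Y_i'\big)\Big)\leq c_1/T\,.$$
  Inner regularity of $|\lambda|$ now gives $|\lambda|(K_a)\leq c_1/T$. Hence $|\lambda|(K)\leq12Rc_1/T=c_2/L$, where $c_2=192R^2c_1$. This proves the first assertion. The second follows from it, from \eqref{eqn:HB}, and from Lemma \ref{lem:seminorm} (ii) applied to $tH$.
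\end{proof}

\subsection{Near short periodic orbits}\label{ss:short}

\begin{defin}
  We call $G$ \tb{$L$-tame} if every point of $\Per_L(G)\setminus\Crit G$ lies in a Darboux chart, with coordinates $(z,w)\in\R^2\times\R^{2n-2}$, in which $\Per_L(G)$ is contained in $\{w=0\}$.
\end{defin}

\begin{prop}\label{prop:tame}
  If $G$ is $L$-tame and $\supp H\cap\Crit G=\varnothing$, then $N_{\zeta,G}(H)\leq3c_2\|H\|/L$.
\end{prop}
\begin{proof}
  By \eqref{eqn:HB} and Proposition \ref{prop:long}, we need to show that $|\lambda|(\Per_L(G)\setminus\Crit G)\leq2c_2/L$ for every dominated $\lambda$. By inner regularity it suffices to prove this bound for a finite disjoint union of compact sets $K_i\subset\Per_L(G)\setminus\Crit G$, each contained in one chart as in the definition. Choose open sets $U_i\subset\R^2$ and $r_0>0$ such that, in these charts, the sets $U_i\times\{|w|<r_0\}$ are pairwise disjoint neighborhoods of the $K_i$ in $M\setminus\Crit G$. Here $|w|$ is the Euclidean norm.

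  Let $h_i\in C_c^\infty(U_i)$ satisfy $\|h_i\|\leq1$. Let $b\fc\R\to[0,1]$ be smooth, equal to $1$ near $0$, and zero on $[1,\infty)$. For $0<r<r_0$ define $H_r\in C^\infty(M)$ to be $h_i(z)\,b(|w|^2/r^2)$ on the $i$-th neighborhood, and zero elsewhere. We claim that
  \begin{equation}\label{eqn:H_r}
    |\eta(G\circ\phi^t_{H_r})-\eta(G)|\leq2c_2|t|/L\qquad\text{for all }\eta\text{ and all }t\,.
  \end{equation}

  Let $0<s<r$. The functions $H_r$ and $H_s$ commute, so $\phi^t_{H_r}=\phi^t_{H_r-H_s}\circ\phi^t_{H_s}$. Their difference has norm at most $1$, and its support is disjoint from $\Per_L(G)$. Applying \eqref{eqn:integrated} to $(\phi^t_{H_s})_*\eta$, we get
  $$|\eta(G\circ\phi^t_{H_r})-\eta(G\circ\phi^t_{H_s})|\leq c_2|t|/L\,.$$
  Next, cutting off a linear function of $w$ in each neighborhood, we obtain a Hamiltonian flow $\sigma^s$ on $M$ whose vector field, near each $\supp h_i\times\{0\}$, is a constant unit vector in the $w$-direction. For small $s$, the set $\sigma^{2s}(\supp H_s)$ lies in our neighborhoods and in $\{|w|\geq s\}$, so it misses $\Per_L(G)$. In other words, $\supp H_s$ is disjoint from $\Per_L(G_s)$, where $G_s=G\circ\sigma^{2s}$. Thus \eqref{eqn:integrated} gives
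  $$|\eta(G_s\circ\phi^t_{H_s})-\eta(G_s)|\leq c_2|t|/L\,.$$
  Together, these inequalities bound the left-hand side of \eqref{eqn:H_r} by $2c_2|t|/L+2\|G_s-G\|$. Letting $s\to0$ proves the claim.

  Taking $\eta=\psi_*\zeta$ in \eqref{eqn:H_r}, we see that $\lambda(H_r)\leq N_{\zeta,G}(H_r)\leq2c_2/L$. As $r\to0$, dominated convergence gives
  $$\sum_i\int_{U_i\times\{0\}}h_i\,d\lambda\leq2c_2/L\,.$$
  The supremum of the left-hand side over the $h_i$ is $\sum_i|\lambda|(U_i\times\{0\})$, which is at least $\sum_i|\lambda|(K_i)$.
\end{proof}

\begin{lemma}\label{lem:tame_approx}
  Let $G_0$ be as in Theorem \ref{thm:Robinson} and let $L>0$. Then $G_0$ is a uniform limit of $L$-tame functions $h\circ G_0$, where $h\in C^\infty(\R)$, $0\leq h'\leq1$, and $h'$ vanishes at the critical values of $G_0$.
\end{lemma}
\begin{proof}
  Let $S\subset\R$ consist of the critical values of $G_0$, together with the values $G_0(x)$ for which there is $t\in(0,L]$ such that $\phi^t_{G_0}(x)=x$ and the eigenvalue $1$ of $d_x\phi_{G_0}^t$ has algebraic multiplicity greater than two. Here too we may take $t\in[L/2,L]$, so $S$ is compact. If such $x$ is noncritical, then $1$ is an eigenvalue of an iterate of the linearized return map of its orbit. By the theorems of Sard and Robinson, $S$ therefore has measure zero. Hence there are smooth functions $h$, uniformly as close to the identity as we wish, with $0\leq h'\leq1$ and $h'|_S=0$. We show that $G=h\circ G_0$ is $L$-tame.

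  Let $x\in\Per_L(G)\setminus\Crit G$. Then $G_0(x)\notin S$. On the levels near $G_0(x)$ the flow of $G$ is that of $G_0$, run at the speed $h'\in(0,1]$. Thus near $x$ we have $\Per_L(G)\subset\Per_L(G_0)$. Let $t_0$ be the minimal period of $x$ under the flow of $G_0$. Take a short flow box of $G_0$ with $q(x)=0$, and let $(p,w)\mapsto(p,F_p(w))$ be the return map of $\{q=0\}$ near $x$, with return time close to $t_0$.

  If points of $\Per_L(G_0)\cap\{q=0\}$ converge to $x$, then their periods, chosen in $[L/2,L]$, can only accumulate at multiples $kt_0\leq L$. So each such point $(p,w)$ close to $x$ satisfies $F_p^k(w)=w$ for some $1\leq k\leq L/t_0$. Since $G_0(x)\notin S$, the implicit function theorem shows that for each of these $k$ the equation has a unique solution near $x$, depending smoothly on $p$. By uniqueness it is the solution $w(p)$ for $k=1$. Hence near $x$ the set $\Per_L(G_0)$ lies in the surface $\{w=w(p)\}$. On this surface $\omega$ restricts to $dp\wedge dq$, so it is symplectic. By the local normal form of symplectic submanifolds, it is given by $\{w=0\}$ in a suitable Darboux chart.
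\end{proof}

\subsection{Conclusion of the proof}\label{ss:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $G_0$ be as in Theorem \ref{thm:Robinson}, let $L>0$, and let $G=h\circ G_0$ be as in Lemma \ref{lem:tame_approx}. Note that $\Crit G=\{h'\circ G_0=0\}$. Given $\epsilon>0$, choose a smooth $\kappa\fc\R\to[0,1]$ which equals $1$ near $\{h'=0\}$ and vanishes where $h'\geq\epsilon$. For $H\in C^\infty(M)$ we have
  $$\{G,\kappa(G_0)H\}=\kappa(G_0)\,h'(G_0)\,\{G_0,H\}\,,$$
  while $(1-\kappa(G_0))H$ is supported away from $\Crit G$. By Lemma \ref{lem:seminorm} (i) and Proposition \ref{prop:tame}, every proper symplectic $\eta$ satisfies $N_{\eta,G}(H)\leq\epsilon\|\{G_0,H\}\|+3c_2\|H\|/L$. Letting $\epsilon\to0$, we get
  $$N_{\eta,G}(H)\leq3c_2\|H\|/L\qquad\text{for all }H\in C^\infty(M)\,.$$

  Now let $\zeta$ be proper and symplectic, and let $\phi\in\Ham(M)$ be generated by $(H_s)_{s\in[0,1]}$. By Lemma \ref{lem:seminorm} (ii),
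  $$|\zeta(G\circ\phi)-\zeta(G)|\leq\frac{3c_2}L\max_s\|H_s\|\,.$$
  Let first $G\to G_0$ uniformly with $L$ fixed, and then $L\to\infty$. We obtain $\zeta(G_0\circ\phi)=\zeta(G_0)$. The functions $G_0$ are dense in $C(M)$, so $\zeta$ is invariant.

  Item (i) now follows from \eqref{eqn:decomp}, and item (ii) from Lemma \ref{lem:proper} (ii).
\end{proof}

If $\tau_0$ represents an invariant quasi-state and $\phi$ displaces a compact set $K$, then $2\tau_0(K)=\tau_0(K\sqcup\phi(K))\leq1$. Thus
\begin{equation}\label{eqn:half}
  \tau_0(K)\leq\tfrac12\qquad\text{for every displaceable compact }K\,.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  Decompose $\zeta$ as in \eqref{eqn:decomp}.

  (i) If $a>0$, a set which is superheavy for $\zeta$ is superheavy for $\zeta_0$, so by \eqref{eqn:half} it is not displaceable.

  (ii) Here $\zeta$ is invariant and simple, so $\tau$ vanishes on displaceable compact sets by \eqref{eqn:half}. If $\supp f$ is displaceable, \eqref{eqn:rep} gives $|\zeta(f)|\leq\zeta(|f|)=0$.

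  (iii) A $\{0,1\}$-valued topological measure is not a convex combination of two distinct ones with positive coefficients. So if $a<1$, then $\pi_*\zeta=\pi_*\nu$ is simple and linear, and hence a delta-measure. If $a=1$, then $\pi_*\zeta$ is invariant, because $\phi\times\id\in\Ham(M)$ for $\phi\in\Ham(S^2)$. Its topological measure thus vanishes on smooth closed disks of less than half the total area, as these are displaceable. The complement of a closed solid set $K\neq S^2$ with at least half the area is an open disk, which is exhausted by such disks. Hence $K$ is superheavy. This property characterizes the median quasi-state, see \cite[Theorem 1.2]{DZ}.
\end{proof}

\section{Soft constructions and the Wasserstein distance}\label{s:applications}

\subsection{The linearity criterion}\label{ss:pf_linearity}

\begin{lemma}\label{lem:large_null}
  Let $\tau$ represent a proper symplectic quasi-state $\zeta$, let $\mu$ be a Borel probability measure, and let $\epsilon>0$. Then there is $D\in\cD$ with $\mu(\Int D)>1-\epsilon$ and $\tau(D)<\epsilon$.
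\end{lemma}
\begin{proof}
  Choose $r$ smaller than the injectivity radius, with $2m_\zeta(4r)<\epsilon$. The Vitali--Besicovitch covering theorem provides pairwise disjoint closed geodesic balls $D_1,\dots,D_k$ of diameter at most $r$ and total $\mu$-measure greater than $1-\epsilon$. Isotope $\Gamma$ off their centers, and then radially off the balls. Join $\Gamma,D_1,\dots,D_k$ in a chain by $k$ disjoint smooth arcs, the first of which starts at a vertex of $\Gamma$. We take the arcs to meet these sets only at their endpoints, and to be transverse to the boundaries of the balls. Let $X$ be the union of $\Gamma$, the balls, and the arcs.

  Divide each arc, and each edge of $\Gamma$, into an odd number, at least three, of consecutive closed segments of length at most $r$. Let $B$ be the union of the even-numbered segments. Let $A$ be the union of the odd-numbered segments, the vertices, and the balls. Then $X=A\cup B$, the components of $A$ and of $B$ have diameter at most $3r$, and $A\cap B$ is the finite set of division points.

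  Near each division point $X$ is a smooth curve, so it is the $x_1$-axis in a suitable Darboux chart centered at that point. Small cubes in these charts are necks for $(A,B)$, after replacing $z_1$ by $-z_1$ if necessary. If they are small enough, Lemma \ref{lem:cut} gives $\tau(X)\leq2m_\zeta(4r)<\epsilon$.

  Finally, $X$ has arbitrarily small closed neighborhoods $D$ which are boundary connected sums of a regular neighborhood of $\Gamma$ with $k$ balls. These belong to $\cD$. By regularity, a small enough one satisfies $\tau(D)<\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linearity}]
  If the quasi-state $\zeta$ is linear, take $\mu=\zeta$. If it is not, then $a>0$ in \eqref{eqn:decomp}; let $\tau_0$ represent $\zeta_0$. For any $\mu$, Lemma \ref{lem:large_null} yields $D_k\in\cD$ with $\mu(D_k)\to1$ and $\tau_0(D_k)\to0$. Then $\limsup_k\tau(D_k)\leq1-a<1$.
\end{proof}

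\subsection{Lower bounds on the Wasserstein distance}\label{ss:pf_conj}

From here on, metric notions refer to $d$, and $d_x=d(x,\cdot)$. Every $1$-Lipschitz $f$ satisfies $f\leq f(x)+d_x$, so
$$W_1(\zeta,\delta_x)=\zeta(d_x)\,.$$
Also, $W_1\leq\diam M$. The space of quasi-states is compact in the topology of pointwise convergence, by Tychonoff's theorem. By the Arzel\`a--Ascoli theorem and the density of Lipschitz functions, this topology is induced by $W_1$. Simple quasi-states form a closed subset, and so do symplectic ones.

\begin{proof}[Proof of Theorem \ref{thm:conj} (i)]
  Choose $r>0$ such that all closed balls of radius $2r$ are displaceable. Let $\zeta$ be simple, with $\zeta(d_x)<r$ for some $x$. The function $f=\max(d_x-r,0)$ is $1$-Lipschitz, and $\zeta(f)=0$.

  Let $\eta\in\cS$, and write $\eta=(1-a)\nu+a\eta_0$ as in \eqref{eqn:decomp}, with $\nu$ arbitrary if $a=1$. If $a>0$, then by Theorem \ref{thm:main} and \eqref{eqn:half} the topological measure of $\eta_0$ is at least $\frac12$ on $\{f\geq r\}$, whence $\eta_0(f)\geq r/2$. In any case $W_1(\zeta,\eta)\geq\eta(f)\geq ar/2$. Since $W_1(\eta,\nu)\leq a\diam M$, we conclude that
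  $$W_1(\zeta,\cP)\leq W_1(\zeta,\eta)+a\diam M\leq\Big(1+\frac{2\diam M}r\Big)W_1(\zeta,\eta)\,.$$
  This proves the assertion for simple quasi-states near $\Delta$.

  As $W_1$ is bounded, it remains to show that Aarnes quasi-states with $W_1(\zeta,\Delta)\geq r$ stay at a positive distance from $\cS$. Suppose that $\zeta_k$ are such quasi-states, built from measures $\mu_k$, and that $W_1(\zeta_k,\cS)\to0$. Passing to a subsequence, we may assume that $\zeta_k\to\zeta$, and that $\mu_k\to\mu$ weakly. The limit $\zeta$ is simple, symplectic, and not a delta-measure, so it is proper. Lemma \ref{lem:large_null} gives an embedded closed ball $D$ with $\mu(\Int D)>\frac12$ and $\tau(D)<1$. By \eqref{eqn:rep} there is $f\geq1_D$ with $\zeta(f)<1$. For large $k$, however, $\mu_k(D)>\frac12$. Since $D$ is solid, this implies $\zeta_k(f)\geq1$, contradicting $\zeta_k\to\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj} (ii)]
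  Let $k$ be such that each closed ball can be covered by $k$ closed balls of a quarter of its radius. By item (i), it suffices to show that
  $$W_1(\zeta,\Delta)\leq(2k+1)\,W_1(\zeta,\nu)$$
  for all simple $\zeta$ and all $\nu\in\cP$. Put $\rho=W_1(\zeta,\Delta)=\min_y\zeta(d_y)$, and let the minimum be attained at $x$. We may assume that $\rho>0$. For each $y$, the function $|d_y-\zeta(d_y)|$ is $1$-Lipschitz and $\zeta$ vanishes on it. Hence
  $$\int_M|d_y-\zeta(d_y)|\,d\nu\leq W_1(\zeta,\nu)\,.$$
  It follows that $\nu(\{d_x>2\rho\})\leq W_1(\zeta,\nu)/\rho$, and that $\nu(\{d_y\leq\rho/2\})\leq2W_1(\zeta,\nu)/\rho$ for every $y$. The first set and $k$ sets of the second kind cover $M$. Therefore $1\leq(2k+1)W_1(\zeta,\nu)/\rho$.
\end{proof}

\subsection{A metric for which the conjecture fails}\label{ss:counterexample}

We use expander graphs. There are $b,h>0$ and finite graphs $\Gamma_k$ of degree at most $b$, having an odd number $v_k\to\infty$ of vertices, with the following property: any set $S$ of at most $v_k/2$ vertices is joined to its complement by at least $h|S|$ edges. For instance, take the Margulis graphs on $(\Z/m\Z)^2$ with $m$ odd \cite[Section 8]{HLW}, discarding loops and repeated edges.

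\begin{proof}[Proof of Theorem \ref{thm:conj} (iii)]
  Fix $x_\infty\in M$. Embed the $\Gamma_k$ smoothly in pairwise disjoint closed balls in $M\setminus\{x_\infty\}$ which converge to $x_\infty$. Give $\Gamma_k$ the path metric in which all the edges have the same length $e_k$, chosen so that $\diam\Gamma_k=2^{-k}$. For $x\in\Gamma_k$ and $y\in\Gamma_j$ with $j\neq k$, put $d(x,x_\infty)=2^{-k}$ and $d(x,y)=2^{-k}+2^{-j}$. This is a metric on the closed set $\{x_\infty\}\cup\bigcup_k\Gamma_k$, inducing its topology. By Hausdorff's extension theorem \cite{Hausdorff}, it extends to a metric $d$ inducing the topology of $M$.

  Let $\mu_k$ be the uniform probability measure on the vertices of $\Gamma_k$. As $v_k$ is odd, no set has measure $\frac12$, so its Aarnes quasi-state $\zeta_k$ is defined. A connected subgraph of $\Gamma_k$ is solid in $M$. It is thus superheavy for $\zeta_k$ if it contains more than half of the vertices. In particular $\Gamma_k$ is superheavy, and $W_1(\zeta_k,\Delta)\leq2^{-k}$.

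  Put $A=b/h$ and $B=A(A+1)+1$. We claim that
  \begin{equation}\label{eqn:concentration}
    W_1(\zeta_k,\mu_k)\leq(A+B+1)e_k\,.
  \end{equation}
  Let $f$ be $1$-Lipschitz, and let $s_0$ be a median of its values at the vertices of $\Gamma_k$. Apply the expansion property to the vertex sets $\{f>s\}$ for $s>s_0$ and $\{f<s\}$ for $s<s_0$, and integrate in $s$. This gives
  $$\int_M|f-s_0|\,d\mu_k\leq\frac1{hv_k}\sum_{\text{edges }xy}|f(x)-f(y)|\leq Ae_k\,.$$
  Delete the vertices at which $|f-s_0|>Be_k$. Their number $v'$ is at most $Av_k/B$. Suppose that each component of the remaining graph has at most $v_k/2$ vertices. All the edges leaving a component end at deleted vertices, so $h(v_k-v')\leq bv'$. Then $v_k\leq(A+1)v'<v_k$, which is absurd. Hence some component is superheavy. On it, edges included, $|f-s_0|\leq(B+1)e_k$. Therefore $|\zeta_k(f)-s_0|\leq(B+1)e_k$, and \eqref{eqn:concentration} follows.

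  On the other hand, for every $x\in M$ the triangle inequality gives
  $$W_1(\mu_k,\delta_x)=\int_Md_x\,d\mu_k\geq\frac12\iint d(y,y')\,d\mu_k(y)\,d\mu_k(y')\,.$$
  The degrees are bounded and $v_k\to\infty$, so the right-hand side divided by $e_k$ tends to infinity. By \eqref{eqn:concentration}, $W_1(\zeta_k,\Delta)/e_k\to\infty$ as well. Since $\mu_k\in\cS$, we obtain
  $$W_1(\zeta_k,\Delta)\to0\qquad\text{and}\qquad\frac{W_1(\zeta_k,\cS)}{W_1(\zeta_k,\Delta)}\to0\,.$$
  Thus no $c>0$ works in any neighborhood of $\Delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aarnes_QS} J.~F. Aarnes. Quasi-states and quasi-measures. \emph{Adv. Math.}, 86:41--67, 1991.

\bibitem{Aarnes_Pure} J.~F. Aarnes. Pure quasi-states and extremal quasi-measures. \emph{Math. Ann.}, 295:575--588, 1993.

\bibitem{Aarnes_Constr} J.~F. Aarnes. Construction of non-subadditive measures and discretization of Borel measures. \emph{Fund. Math.}, 147:213--237, 1995.

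\bibitem{Aarnes_Rustad} J.~F. Aarnes and A.~B. Rustad. Probability and quasi-measures -- a new interpretation. \emph{Math. Scand.}, 85:278--284, 1999.

\bibitem{Abraham_Marsden} R.~Abraham and J.~E. Marsden. \emph{Foundations of mechanics}. Benjamin/Cummings, second edition, 1978.

\bibitem{AM} N.~Alon and V.~D. Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. \emph{J. Combin. Theory Ser. B}, 38:73--88, 1985.

\bibitem{Banyaga} A.~Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. \emph{Comment. Math. Helv.}, 53:174--227, 1978.

\bibitem{Butler_q} S.~V. Butler. q-Functions and extreme topological measures. \emph{J. Math. Anal. Appl.}, 307:465--479, 2005.

\bibitem{Butler_Decomp} S.~V. Butler. Decompositions of signed deficient topological measures. arXiv:1902.07868.

\bibitem{Dickstein_thick} A.~Dickstein. Quantitative thick-fiber property. arXiv:2611.31071.

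\bibitem{DZ_Approx} A.~Dickstein and F.~Zapolsky. Approximation of quasi-states on manifolds. \emph{J. Appl. Comput. Topol.}, 3:221--248, 2019.

\bibitem{DZ} A.~Dickstein and F.~Zapolsky. Constraints on symplectic quasi-states. arXiv:2407.08014.

\bibitem{EP} M.~Entov and L.~Polterovich. Quasi-states and symplectic intersections. \emph{Comment. Math. Helv.}, 81:75--99, 2006.

\bibitem{Hausdorff} F.~Hausdorff. Erweiterung einer Hom\"oomorphie. \emph{Fund. Math.}, 16:353--360, 1930.

\bibitem{HLW} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 43:439--561, 2006.

\bibitem{LS} F.~Laudenbach and J.-C. Sikorav. Hamiltonian disjunction and limits of Lagrangian submanifolds. \emph{Internat. Math. Res. Notices}, (4):161--168, 1994.

\bibitem{Robinson} R.~C. Robinson. Generic properties of conservative systems. \emph{Amer. J. Math.}, 92:562--603, 1970.

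\bibitem{Svistula} M.~G. Svistula. A signed quasi-measure decomposition. \emph{Vestnik Samar. Gos. Univ. Estestvennonauchn. Ser.}, 2008. In Russian.

\end{thebibliography}

\end{document}
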